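\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage,framed}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cube}{\{\pm1\}^d}
\newcommand{\TVD}{d_{\mathrm{tv}}}
\newcommand{\Probe}{\textnormal{\textsc{Probe}}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\sign}{sign}

\title{An Adaptive Attack on Every Turnstile Streaming Algorithm\\ for $\ell_0$ Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Does an adaptive adversary make it harder to count distinct elements in a stream of insertions and deletions? Known attacks answer this only for restricted algorithms, such as linear sketches, and recent algorithms escape these attacks by refreshing their randomness. We give an attack that assumes nothing about the algorithm except a bound on its memory. One explicit black-box adversary makes $2^{O(\sqrt{s\log s})}$ queries on a universe of size $O(s)$, and causes every $s$-bit algorithm for the $\ell_0$ gap norm problem to err on the last query with probability $0.49$. The attack works for every constant gap, and even if the algorithm has a secret random oracle.

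Consequently, on streams of length $m\ge n^2$ over a universe of size $n$, robustness requires $\Omega(\min\{n,\log^2m/\log\log m\})$ bits, whereas $O(\log m\log\log m)$ bits solve the same problem at all times on an oblivious stream. This is an unconditional, nearly quadratic separation between oblivious and adaptive turnstile streaming for distinct elements. On streams of length $2^{\sqrt{n\log n}}$, approximating $\ell_0$ within a constant factor takes $\Omega(n)$ bits adaptively and $\tilde O(\sqrt n)$ bits obliviously. The lower bound extends to every frequency moment, and scales nearly as $\eps^{-2}$ for $(1\pm\eps)$-approximation.
\end{abstract}

\section{Introduction}
A streaming algorithm reads a long sequence of updates and keeps a short summary from which some statistic of the data can be estimated. For most statistics the summary has to be random, and the classical analysis takes the stream to be \emph{oblivious}, that is, chosen without regard to this randomness. The assumption fails as soon as the source of the data can see the estimates and react to them. This paper is about how much memory it costs to drop the assumption.

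\paragraph{The adversarially robust streaming model.}
We use the model of Ben-Eliezer, Jayaram, Woodruff and Yogev~\cite{BJWY22}. A vector $\bx\in\mathbb Z^n$ starts at zero and receives $m$ updates, each of which adds an integer of magnitude at most $\poly(n)$ to one coordinate. The algorithm gives an output after each update. The adversary sees the output, but not the memory, and then picks the next update. The statistics of interest are the number of distinct elements $F_0(\bx)=\|\bx\|_0=|\{i:x_i\ne0\}|$ and the moments $F_p(\bx)=\sum_i|x_i|^p$. Two correctness requirements are in use.

\begin{definition}
An algorithm is \emph{robust at each time} if, for every adversary and every fixed $t\le m$, its $t$-th output is correct with probability at least $2/3$. It is \emph{robust at all times} if, for every adversary, with probability at least $2/3$ all of its outputs are correct.
\end{definition}

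The first form of guarantee is the one defined in~\cite{GLWYZ24,GLWYZ26b}, and the second is the one in~\cite{GLLMWYZ26}. Our lower bounds hold for the first, and therefore for both.

\paragraph{Insertion-only streams.}
Without deletions, a frequency moment can change significantly only a few times. This has been used to obtain robust algorithms whose space is within polylogarithmic factors of the oblivious optimum~\cite{BJWY22,WZ21}. Large separations between the two models are known for other kinds of problems. Kaplan, Mansour, Nissim and Stemmer~\cite{KMNS21} designed one from adaptive data analysis and bounded-storage cryptography. Others concern search problems, such as graph coloring~\cite{CGS22} and finding a missing item~\cite{CS24}.

\paragraph{Turnstile streams.}
With deletions, the standard algorithms are linear sketches: they store $A\bx$ for a random matrix $A$ with $r$ rows. Hardt and Woodruff~\cite{HW13} broke real linear sketches for $\ell_2$ with polynomially many adaptive queries. Gribelyuk, Lin, Woodruff, Yu and Zhou~\cite{GLWYZ24}, whose work is our starting point, broke integer linear sketches for $\ell_0$ with $\tilde O(r^8)$ queries, and later treated integer sketches for $\ell_p$~\cite{GLWYZ25}. Cohen, Nelson, Sarl\'os, Singhal and Stemmer~\cite{CNSSS24} gave a quadratic attack on linear and union-composable cardinality sketches. Cohen and Stemmer~\cite{CS26} gave a nearly quadratic attack on linear $\ell_2$ sketches, which allows the estimator to keep state. In all of these results the algorithm sees each query through one fixed sketching map. The attack of~\cite{GLWYZ24} was offered as progress on a question that makes no such restriction:
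\begin{quote}
\emph{Is there a natural statistic whose estimation on turnstile streams needs more space against an adaptive adversary than against an oblivious one?}
\end{quote}

\paragraph{Beyond linear sketches.}
The restriction turned out to matter. The authors of~\cite{GLWYZ24} found robust algorithms that use $\poly(1/\eps,\log n)$ bits when $m=\poly(n)$, first for $F_2$~\cite{GLWYZ26a} and then for all $p\in[0,2]$~\cite{GLWYZ26b}. With Lyu and Majid, they reduced the space for $F_2$ to $\eps^{-2}\polylog(n)$~\cite{GLLMWYZ26}. These algorithms keep starting new sketches, and they train the new sketches on the adversary's own queries. No earlier attack applies to them. To our knowledge, no lower bound beyond the oblivious ones was known for unrestricted robust algorithms for any frequency moment. It was thus possible that, for these problems, robustness costs nothing.

\subsection{Our Results}
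We answer the question above affirmatively, for the very problem studied in~\cite{GLWYZ24}.

\begin{definition}[$\ell_0$ gap norm problem~\cite{GLWYZ24}]
Fix constants $0<\alpha<\beta<1$. The required output is $0$ when $\|\bx\|_0\le\alpha n$ and $1$ when $\|\bx\|_0\ge\beta n$. In between, both outputs are correct.
\end{definition}

\begin{theorem}[Informal version of Theorem~\ref{thm:gap}]\label{thm:intro}
For all constants $0<\alpha<\beta<1$ there is a constant $C$ with the following property. For $n\ge Cs$, one explicit adversary makes $n\cdot2^{O(\sqrt{s\log s})}$ updates and causes every $s$-bit algorithm for the $\ell_0$ gap norm problem to err on its last output with probability at least $0.49$. Hence for $m\ge n^2$, a robust algorithm needs
\[
\Omega\left(\min\left\{n,\ \frac{\log^2m}{\log\log m}\right\}\right)\text{ bits.}
\]
The same bound holds for approximating $F_p$ within any constant factor, for every $p\ge0$.
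\end{theorem}

The algorithm may use unbounded time, fresh coins, and a secret random string that is not charged to its memory. The adversary uses only the outputs. It runs in time polynomial in the length of the stream and stores $\poly(s)$ numbers, so cryptography gives no protection.

Table~\ref{tab} compares the theorem with oblivious upper bounds. In its first row, the oblivious algorithm is correct at all times and pays for its random bits, so the separation holds under either correctness requirement. For $m=\poly(n)$, the algorithm of~\cite{GLWYZ26b} shows that the separation can be no more than polynomial.

\begin{table}[ht]
\centering\small
\begin{tabular}{lllll}
\hline
Problem & Correct at & Stream length & Oblivious & Adaptive (this paper)\\
\hline
$\ell_0$ gap norm & all times & $n^2\le m\le2^{\sqrt n}$ & $O(\log m\log\log m)$ & $\Omega(\log^2m/\log\log m)$\\
$\ell_0$, factor $2$ & all times & $m=2^{\sqrt{n\log n}}$ & $\tilde O(\sqrt n)$ & $\Omega(n)$\\
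$\ell_0$, factor $2$ & each time & $m=n^2$ & $O(\log n\log\log n)$ & $\Omega(\log^2n/\log\log n)$\\
$F_2$, factor $2$ & each time & $m=n^2$ & $O(\log n)$ & $\Omega(\log^2n/\log\log n)$\\
\hline
\end{tabular}
\caption{Space in bits. The oblivious bounds come from Lemma~\ref{lem:oblivious}, the median of $O(\log m)$ copies of~\cite{KNW10}, a constant number of copies of~\cite{KNW10}, and~\cite{AMS99}, respectively.}
\label{tab}
\end{table}

The cost of adaptivity multiplies the usual cost of accuracy. It is also present when no frequency is ever negative.

\begin{theorem}[Informal version of Theorem~\ref{thm:eps}]
Fix $p\ge0$. For a constant $c>0$, all $m\ge n^2$ and all $n^{-c}\le\eps\le c$, a robust $(1\pm\eps)$-approximation of $F_p$ needs
\[
\Omega\left(\min\left\{n,\ \frac{\log^2m}{\eps^2\log(\eps^{-1}\log m)}\right\}\right)\text{ bits.}
\]
For $p\ne1$, this holds even if all frequencies stay in $\{0,1,2\}$.
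\end{theorem}

Two questions remain open. We do not know whether $\log^2m$ is the right order of growth. Also, if one asks for a \emph{multiplicative} approximation at \emph{all} times on streams of \emph{polynomial} length, then the known oblivious algorithms already use about $\log^2n$ bits, and our bound does not exceed this. For multiplicative $\ell_0$ estimation at all times, our separation starts at slightly superpolynomial lengths, such as $m=n^{(\log\log n)^3}$.

\subsection{Technical Overview}
The adversary first inserts an encoding of a vector $v\in\cube$, where $d=O(s)$. To query $u\in\cube$, it subtracts the encoding of $u$, reads the output, and adds the encoding back. The output says whether $u$ is near to $v$ or far from it. A uniform $u$ should be called far. We look for a near vector that is called far almost as often.

A fingerprinting attack would ask queries correlated with $v$, find out which parts of $v$ the algorithm remembers, and avoid those parts. But such queries reveal $v$. An algorithm with writable memory can use them to replace the exposed parts by new ones, which is how the algorithms of~\cite{GLWYZ26a,GLWYZ26b} survive. We need queries from which the adversary learns and the algorithm does not.

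\paragraph{Splitting the target into votes.}
Let $v$ be the coordinatewise majority of $H$ independent uniform vectors $r_1,\dots,r_H$. A query is also a noisy majority of $H$ votes. If all votes are fresh coins, the query is uniform. If most of them are close to the true votes $r_j$, the query is near $v$. We move from the first case to the second one vote at a time.

This gains a factor of $H$ twice. By the chain rule, the memory holds only about $s/H$ bits on a typical $r_j$, given the earlier votes. Moreover, one vote has correlation $O(1/\sqrt H)$ with the majority, so information about it is damped by another factor of $H$ when it reaches a query. When $H^2\approx s/\log s$, hypercontractivity shows that using the true $j$-th vote cannot turn a sufficiently rare event into a likely one. Here rare means probability $1/\poly(s)$.

\paragraph{Hiding queries among decoys.}
Each query that uses $r_j$ is placed at a random position among $\poly(s)$ \emph{decoys}, which use only $r_1,\dots,r_{j-1}$. An $s$-bit memory forgets almost every decoy, so for a random decoy it is rare to have a lasting effect. By the previous paragraph, it is also rare for the hidden query. The algorithm therefore behaves as though it were rewound after each hidden query, while the adversary keeps the answer. Related arguments appear in lower bounds for the needle problem~\cite{LZ23}, and hypercontractivity has long been used against short messages~\cite{GKKRW08}.

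\paragraph{Adding one vote.}
Against a rewound algorithm, we tune the $j$-th vote with one online learner per coordinate. Learner $i$ is rewarded when the answer is ``far'' and penalized for moving away from the $i$-th bit of $r_j$. It trains on queries that use only the earlier coordinates of the vote. To hurt this learner, the algorithm would have to predict the next bit of $r_j$, and its total ability to do so is bounded by its information about $r_j$. The training signal is the correlation score of fingerprinting codes~\cite{Tar08,SU15}, as in~\cite{GLWYZ24}. The coordinate-by-coordinate structure is in the spirit of Yao's next-bit argument~\cite{Yao82} and of online tampering algorithms~\cite{EMM20}.

\paragraph{The recursion.}
Each decoy for vote $j$ is produced by a new run of the whole attack on the first $j-1$ votes. This gives a tree of depth $H$ and degree $\poly(s)$, and hence $2^{O(\sqrt{s\log s})}$ queries. (A recursive adversary of a different kind was used for missing item finding in~\cite{CS24}.) The algorithm may concentrate its memory on a few votes, and we do not know which. One further learner at each level decides whether to use the vote or to skip it. The majority tolerates a small fraction of skipped votes.

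\section{Preliminaries}
We write $[n]=\{1,\dots,n\}$ and take logarithms in base two. For $y\in[-1,1]^d$, the notation $\xi\sim y$ means that $\xi\in\cube$ has independent coordinates with $\E\xi_i=y_i$. The vector $y^{\le t}$ agrees with $y$ on the first $t$ coordinates and is zero elsewhere, and $y^{<t}=y^{\le t-1}$. A function $f$ on $\cube$ is identified with its multilinear extension $f(y)=\E_{\xi\sim y}f(\xi)$. Multilinearity gives
\begin{equation}\label{eq:multi}
f(y)-f(0)=\sum_{i=1}^dy_i\,\partial_if(y^{<i}),\qquad
\partial_if(y^{<i})=\E_{\xi\sim y^{<i}}[f(\xi)\xi_i].
\end{equation}
We also use that a sum of $t$ independent uniform signs takes each value with probability at most $1/\sqrt t$.

\subsection{Online Gradient Ascent}
The next lemma is the standard regret bound of~\cite{Zin03} with stochastic gradients. Let $\Pi_L$ denote projection onto an interval $L$.

\begin{lemma}\label{lem:regret}
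Let $L\subseteq[-1,1]$ be a closed interval, $z_1\in L$ and $D>0$. In round $k\in[K]$, a differentiable concave function $h_k$ is chosen, possibly depending on the past. Then $g_k\in[-2,2]$ is drawn, with mean $h_k'(z_k)/D$ given the past and $h_k$, and $z_{k+1}=\Pi_L(z_k+g_k/\sqrt K)$. The regret
\[
R=\max\Big\{0,\ \max_{z\in L}\frac1K\sum_{k=1}^K\big(h_k(z)-h_k(z_k)\big)\Big\}
\]
satisfies $\E R\le8D/\sqrt K$.
\end{lemma}
\begin{proof}
For $z\in L$ we have $(z_{k+1}-z)^2\le(z_k-z)^2-2g_k(z-z_k)/\sqrt K+4/K$. Summing gives $\sum_kg_k(z-z_k)\le4\sqrt K$. Let $e_k=h_k'(z_k)/D-g_k$. By concavity,
\[
KR/D\le4\sqrt K+\Big|\sum_ke_k\Big|+\Big|\sum_ke_kz_k\Big|.
\]
Both sums are martingales whose increments have second moment at most $4$. So each has expected absolute value at most $2\sqrt K$.
\end{proof}

\subsection{Preliminaries from Information Theory and Boolean Analysis}
Entropy $\mathsf H$ and mutual information $I$ are measured in nats, so an $s$-bit variable has entropy at most $s$. We use the chain rule and Pinsker's inequality $\TVD(P,P')\le\sqrt{d_{\mathrm{KL}}(P\|P')/2}$.

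\begin{lemma}\label{lem:density}
If a distribution $\pi$ on $\cube$ has KL divergence $I$ from the uniform distribution, then $\Pr_{r\sim\pi}[2^d\pi(r)>e^J]\le(I+1)/J$ for every $J>0$.
\end{lemma}
\begin{proof}
The variable $\ln(2^d\pi(r))$ has mean $I$. Its negative part has mean at most $1$, since $x\ln(1/x)\le1$. Apply Markov's inequality to its positive part.
\end{proof}

For $\rho\in(0,1]$ and $\xi\in\cube$, let $T_\rho h(\xi)=\E_{\xi'\sim\rho\xi}h(\xi')$. Norms of functions are taken under the uniform distribution.

\begin{theorem}[Hypercontractivity; see {\cite[Chapter 9]{OD14}}]\label{thm:hyper}
For every $h:\cube\to\mathbb R$ and $q=1+\rho^{-2}$, we have $\|T_\rho h\|_q\le\|h\|_2$.
\end{theorem}

\section{Constructing the Query Distributions}\label{sec:queries}
Throughout Sections~\ref{sec:queries}--\ref{sec:tv}, we fix a constant $\delta\in(0,1/2)$, a correlation $\eta\in(0,1-\delta]$, and integers $s\ge\eta^{-2}$ and $d\ge Cs$. The constant $C$ is sufficiently large in terms of $\delta$, and all hidden constants depend only on $\delta$.

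Let $\gamma=(\delta/20)^3$. Let $H$ be the least odd integer that is at least $\max\{\gamma^{-3},\eta\sqrt{s/\log d}\}$, and set
\[
\rho=\frac{\eta}{\sqrt{\gamma^3H}},\qquad J=\gamma^{-4}\Big(\frac sH+1\Big),\qquad\Lambda=\frac{8J}{\gamma^2}.
\]
Then $\rho\le1$, and
\begin{equation}\label{eq:sizes}
H=O(\sqrt s),\qquad H\Lambda=O(s),\qquad\rho^2\Lambda=O(\eta^2s/H^2+1)=O(\log d).
\end{equation}

Draw $r_1,\dots,r_H\in\cube$ uniformly and independently. The \emph{target} $v$ is defined by $v_i=\sign(\sum_jr_{j,i})$. Fix an even integer $H_0\in[\gamma H,2\gamma H]$. For $y\in[-1,1]^H$, define
\[
\psi(y)=\E\,\sign(\xi_1+\dots+\xi_H+\zeta_1+\dots+\zeta_{H_0}),
\]
where $\xi\sim y$ and the $\zeta$'s are independent uniform signs. The function $\psi$ is multilinear and $\psi(0)=0$. Its derivative $\partial_j\psi$ is the probability that the summands other than $\xi_j$ add up to zero, so
\begin{equation}\label{eq:lip}
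|\partial_j\psi|\le1/\sqrt{\gamma H}\quad\text{on }[-1,1]^H.
\end{equation}

For a matrix $Y\in[-1,1]^{H\times d}$, let $Q(Y)$ be the product distribution on $\cube$ whose $i$-th coordinate has mean $\eta\,\psi(Y_{1,i},\dots,Y_{H,i})$. A matrix with fewer than $H$ rows is padded with zero rows, and $(Y;y)$ denotes $Y$ with the row $y$ appended. Thus the empty matrix gives the uniform distribution, and $Q(Y;0)=Q(Y)$. Also, $Q(Y;y)$ is the mixture of the distributions $Q(Y;\xi)$ over $\xi\sim y$.

We need two properties. The first says that a query sees each row only through heavy noise.

\begin{lemma}\label{lem:smooth}
Let $Y$ have fewer than $H$ rows, and let $F:\cube\to[0,1]$. There is a function $h:\cube\to[0,1]$ such that $\E_{u\sim Q(Y;\xi)}F(u)=T_\rho h(\xi)$ for all $\xi\in\cube$.
\end{lemma}
\begin{proof}
Under $Q(Y;\xi)$, coordinate $i$ has mean $\eta(\mu_i+\nu_i\xi_i)$, where $\mu_i,\nu_i$ depend only on $Y$, $|\mu_i|\le1$, and $|\nu_i|\le1/\sqrt{\gamma H}$. Let $h(\xi')$ be the expectation of $F$ under the product distribution with means $\eta\mu_i+\eta\nu_i\xi_i'/\rho$. These means have magnitude at most $\eta+\gamma\le1$. Averaging this distribution over $\xi'\sim\rho\xi$ gives $Q(Y;\xi)$.
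\end{proof}

The second property says that mostly true votes give a query near $v$. Put $b_j=(1-\gamma)r_j$. Call row $j$ of $Y$ \emph{faithful} if $\|Y_j-b_j\|_2^2\le\Lambda$. Call it \emph{admissible} if $\|Y_j-b_j^{\le t}\|_2^2\le\Lambda+4$ for some $t\in\{0,\dots,d\}$. Here $\|\cdot\|_2$ is the Euclidean norm. The zero row is admissible.

\begin{lemma}\label{lem:near}
With probability at least $1-\gamma$ over $r_1,\dots,r_H$, the following holds. For every $Y\in[-1,1]^{H\times d}$ that has only admissible rows and at least $(1-\gamma)H$ faithful rows,
\[
\Pr_{u\sim Q(Y)}\big[\langle v,u\rangle\ge(1-\delta)\eta d\big]\ge1-\gamma.
\]
\end{lemma}
\begin{proof}
Fix $t_1,\dots,t_H\in\{0,\dots,d\}$, of which at least $(1-\gamma)H$ equal $d$. Let $B$ have rows $b_j^{\le t_j}$, and consider its $i$-th column $B^{(i)}$. With $\xi\sim B^{(i)}$, write
\[
U=\sum_jr_{j,i},\qquad W=\sum_j(\xi_j-r_{j,i})+\sum_l\zeta_l.
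\]
Then $\E[v_i\psi(B^{(i)})]=1-2\Pr[\sign U\ne\sign(U+W)]$. The summands of $W$ are independent and have mean zero. The variance of $\xi_j-r_{j,i}$ is $2\gamma$ if $i\le t_j$ and $2$ otherwise, so $\E W^2\le6\gamma H$. Hence
\[
\Pr[\sign U\ne\sign(U+W)]\le\Pr\big[|U|\le\gamma^{1/3}\sqrt H\big]+\Pr\big[|W|\ge\gamma^{1/3}\sqrt H\big]\le2\gamma^{1/3}+6\gamma^{1/3}.
\]
The columns are independent. By Hoeffding's inequality and a union bound,
\[
\sum_iv_i\psi(B^{(i)})\ge(1-16\gamma^{1/3}-\gamma)d
\]
holds for all choices of the $t_j$, except with probability $(d+1)^He^{-\gamma^2d/2}$. This probability is at most $\gamma$, since $H=O(\sqrt d)$ and $d\ge C$.

Given $Y$, take $t_j=d$ for the faithful rows, and take $t_j$ from the definition of admissibility for the other rows. By~\eqref{eq:lip} and Cauchy--Schwarz,
\[
\sum_i|\psi(Y^{(i)})-\psi(B^{(i)})|\le\frac{H\sqrt{d(\Lambda+4)}}{\sqrt{\gamma H}}\le\gamma d,
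\]
where the last step uses $H\Lambda=O(s)$ and $d\ge Cs$. So $\E_{u\sim Q(Y)}\langle v,u\rangle\ge(1-18\gamma^{1/3})\eta d$. By Hoeffding's inequality, $\langle v,u\rangle$ falls more than $\gamma\eta d$ below its mean with probability at most $e^{-\gamma^2\eta^2d/2}\le e^{-\gamma^2C/2}\le\gamma$. Finally, $19\gamma^{1/3}\le\delta$.
\end{proof}

\section{Attack Against Stateful Sketches}\label{sec:attack}
We attack the following model. Section~\ref{sec:streams} shows that it captures every turnstile algorithm.

\begin{definition}
An \emph{$s$-bit stateful sketch} consists of two arbitrary randomized maps. The first takes a vector $v\in\cube$ to a state in $\{0,1\}^s$. The second takes a state and a query $u\in\cube$ to a new state and an answer, which is either $0$ (``near'') or $1$ (``far''). Each application of a map uses fresh coins.
\end{definition}

\begin{theorem}\label{thm:main}
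For every $\delta\in(0,1/2)$ there is a constant $C$ such that, for all $\eta\in(0,1-\delta]$, $s\ge\eta^{-2}$ and $d\ge Cs$, there is an adversary with the following property. It chooses $v\in\cube$, makes
\[
2^{O(\eta\sqrt{s\log d}+\log d)}
\]
adaptive queries, and outputs a vector $u^{\mathrm{near}}$. Let $u^{\mathrm{far}}\in\cube$ be uniform and independent of the interaction. Then for every $s$-bit stateful sketch, if either vector is used as the next query,
\[
\Pr\big[u^{\mathrm{far}}\text{ is answered }0\big]+\Pr\big[u^{\mathrm{near}}\text{ is answered }1\text{ and }\langle v,u^{\mathrm{near}}\rangle\ge(1-\delta)\eta d\big]\ge1-\delta.
\]
The number of queries is determined by coins that the adversary tosses in advance. The adversary stores $\poly(d)$ numbers and performs $2^{O(\eta\sqrt{s\log d}+\log d)}$ arithmetic operations.
\end{theorem}

The adversary does not depend on the sketch. The theorem therefore also covers sketches with a free read-only random string: fix the string, apply the theorem, and average.

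\subsection{Construction and Analysis Overview}
The attack is given in Figure~\ref{fig}. It uses a bonus $w$ for faithful rows, a penalty weight $\lambda$, a number of rounds $K$, and a round length $N$:
\[
w=\frac1{\gamma H},\qquad\lambda=\frac w\Lambda,\qquad K=\left\lceil\Big(\frac{8(d+1)^2}{\gamma^4w}\Big)^2\right\rceil,\qquad N=\left\lceil s\Big(\frac{KX}{\gamma^2}\Big)^4\right\rceil,
\]
where $X=(d+1)\exp\big(\rho^2(J+(\Lambda+4)/\gamma)\big)$. We have $w\le1$ and $\lambda\le1/4$. By~\eqref{eq:sizes}, each of $K$, $X$ and $N$ is $d^{O(1)}$.

\begin{figure}[t]
\begin{framed}
\noindent\textbf{Attack.} Draw $r_1,\dots,r_H$ and give the target $v$ to the sketch. Run $Y^*\gets\Probe(H)$ and output $u^{\mathrm{near}}\sim Q(Y^*)$.

\medskip\noindent$\Probe(0)$ returns the empty matrix.

\medskip\noindent$\Probe(j)$, for $j\ge1$, returns a matrix with $j$ rows. Inside it, a \emph{decoy} means: run $Y\gets\Probe(j-1)$, query $u\sim Q(Y)$, and ignore the answer.
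\begin{enumerate}
\item Run $Y\gets\Probe(j-1)$. With probability $\gamma^2$, \emph{exit early} and return $(Y;0)$.
\item Set $b\gets(1-\gamma)r_j$, $z\gets b$ and $\theta\gets0$. Draw $k^*\in[K]$ uniformly.
\item For rounds $k=1,\dots,K$:
\begin{enumerate}
\item Call $i\in[d]$ \emph{live} if $\sum_{i'<i}(z_{i'}-b_{i'})^2\le\Lambda$. Set $y_i\gets z_i$ for live $i$, and $y_i\gets0$ for the others. Set $c\gets1$ if $\|z-b\|_2^2\le\Lambda$, and $c\gets0$ otherwise.
\item Draw $\sigma\in[N]$ uniformly and run $\sigma-1$ decoys.
\item Run $Y\gets\Probe(j-1)$.
\item If $k=k^*$, return $(Y;y)$ with probability $\theta$, and return $(Y;0)$ otherwise.
\item Draw $i\in[d+1]$ uniformly and $\xi\sim y^{<i}$. Query $u\sim Q(Y;\xi)$, and let $a$ be the answer.
\item If $i\le d$ is live, set $z_i\gets\Pi_{[-1,1]}\big(z_i+(a\xi_i-2\lambda(z_i-b_i))/\sqrt K\big)$.\\
If $i=d+1$, set $\theta\gets\Pi_{[0,1]}\big(\theta+(a+wc)/\sqrt K\big)$.\\
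If $i=1$, set $\theta\gets\Pi_{[0,1]}\big(\theta-a/\sqrt K\big)$.
\item Run $N-\sigma$ decoys.
\end{enumerate}
\end{enumerate}
\end{framed}
\caption{The attack. All variables of $\Probe$ other than $r_1,\dots,r_H$ are local to the call. All calls act on the same sketch, which is never reset.}
\label{fig}
\end{figure}

The live coordinates form a prefix of $[d]$, and
\begin{equation}\label{eq:cap}
\sum_{i\text{ live}}(z_i-b_i)^2\le\Lambda+4,\qquad\text{while}\qquad c=0\ \Longrightarrow\ \sum_{i\text{ live}}(z_i-b_i)^2>\Lambda.
\end{equation}
So every returned row is admissible. If $c=1$, then $y=z$ is faithful. Note also that a call to $\Probe(j)$ depends only on $r_1,\dots,r_j$, the state of the sketch when the call starts, and fresh coins.

\paragraph{Final calls.}
The early-exit coins and the values $k^*$ and $\sigma$ of all calls form the \emph{schedule}. It can be drawn in advance, independently of everything else, and it determines the tree of calls. The call $\Probe(H)$ is \emph{final}, and so is the last recursive call made by a final call. Whether a call is final depends only on the schedule of its ancestors. No query is made after a final call returns. Thus the final call at level $j$ returns the first $j$ rows of $Y^*$, and it leaves the sketch in its last state, which we denote by $M^*$.

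Let $A_j$ be the probability that $M^*$ answers $1$ to a query drawn from $Q(Y_1^*;\dots;Y_j^*)$. Then $A_0$ refers to $u^{\mathrm{far}}$ and $A_H$ refers to $u^{\mathrm{near}}$. Let $\chi_j$ be the indicator that row $j$ of $Y^*$ is faithful. We will show that $A_j-A_{j-1}+w\,\E\chi_j$ is nearly $w$ or larger, on average over $j$.

\paragraph{The real and the rewound process.}
Fix a level $j$ and consider its final call. Let $S_0$ be the state after the recursive call in Step~1. The \emph{real process} starts from $S_0$ and runs Steps~2 and~3 with Step~3(d) deleted, so that all $K$ rounds take place. If the final call does not exit early, it is the real process stopped at Step~3(d) of an independent uniform round.

We use a subscript $k$ for the values in round $k$, taking $z_k$ and $\theta_k$ before the update. Let $Z_k$ be the state just before Step~3(c), and let $S_k$ be the state at the end of the round. For a state $Z$, let $f_Z(y)$ be the probability of the answer $1$ if we start from $Z$, run $Y\gets\Probe(j-1)$, and query $u\sim Q(Y;y)$. The function $f_Z$ is multilinear and is determined by $Z$ and $r_{<j}=(r_1,\dots,r_{j-1})$. Define the \emph{gain}
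\[
G_k=f_{Z_k}(y_k)-f_{Z_k}(0)+wc_k,\qquad\bar G=\frac1K\sum_{k=1}^KG_k.
\]
The \emph{record} of round $k$ is $(\sigma_k,Z_k,i_k,\xi_k,a_k,S_k)$. The records and $r_1,\dots,r_j$ determine $\bar G$.

The \emph{rewound process} is used only in the analysis. It is the real process with Step~3(g) replaced by the following: reset the state to $Z_k$ and run $N-\sigma_k+1$ decoys. In this process the sequence $(\sigma_k,Z_k,S_k)_{k\le K}$ is generated by decoys alone. Hence it is independent of $r_j$, given $S_0$ and $r_{<j}$.

Let $\pi$ be the conditional distribution of $r_j$ given $S_0$ and $r_{<j}$. Let $\mathcal E_j$ be the event that $\pi(r_j)\le e^J2^{-d}$. Informally, $\mathcal E_j$ says that the sketch knows little about $r_j$. We show next that this event usually holds, and that it implies a large gain in the rewound process. The following lemma, proved in Section~\ref{sec:tv}, transfers the gain to the real process.

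\begin{lemma}\label{lem:tv}
The real and the rewound process, started from the same $(S_0,r_1,\dots,r_j)$, can be coupled so that $\Pr[\mathcal E_j\text{ holds and the records differ}]\le\gamma^2$.
\end{lemma}

\subsection{Bounding the Information at Each Level}
The state $S_0$ is taken at a different time for each level. The early exit lets us compare all of these states with the single state $M^*$.

\begin{lemma}\label{lem:info}
$\sum_{j=1}^H\Pr[\mathcal E_j]\ge(1-\gamma^2)H$.
\end{lemma}
\begin{proof}
Let $I_j=I(S_0;r_j\mid r_{<j})$, with $S_0$ taken at level $j$. Let $e_j$ indicate that the final call at level $j$ exits early. Write $e=(e_1,\dots,e_H)$ and $r=(r_1,\dots,r_H)$. The coin $e_j$ is independent of $(S_0,r)$, and $M^*=S_0$ when $e_j=1$. Therefore
\[
\gamma^2I_j\le I(M^*;r_j\mid r_{<j},e_j)\le I(M^*,e;r_j\mid r_{<j}).
\]
Since $e$ is a function of the schedule, it is independent of $r$. By the chain rule,
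\[
\gamma^2\sum_jI_j\le I(M^*,e;r)=I(M^*;r\mid e)\le s.
\]
The expected KL divergence of $\pi$ from the uniform distribution is $I_j$. Lemma~\ref{lem:density} now gives $\sum_j(1-\Pr[\mathcal E_j])\le(s/\gamma^2+H)/J\le\gamma^2H$.
\end{proof}

\subsection{Lower Bounding the Gain}
For $\Delta\in\mathbb R$ and $x\in\{\pm1\}$, define
\[
\phi(\Delta,x)=\max_{|z|\le1}\big(z\Delta-\lambda(z-(1-\gamma)x)^2\big).
\]
This is the best reward for a learner that faces the slope $\Delta$ and whose true bit is $x$.

\begin{lemma}\label{lem:bit}
For every $\Delta\in\mathbb R$ and a uniform sign $x$, we have $\E\,e^{-\phi(\Delta,x)/(4\lambda)}\le1$.
\end{lemma}
\begin{proof}
By symmetry, assume that $t=(1-\gamma)\Delta/(4\lambda)\ge0$. Substituting $z=(1-\gamma)z'$ gives
\[
\frac{\phi(\Delta,x)}{4\lambda}\ge\max_{|z'|\le1}\Big(z't-\frac{(z'-x)^2}4\Big).
\]
If $t\ge1$, the choice $z'=1$ makes this nonnegative for both signs, and we are done. If $t\le1$, take $z'=1$ for $x=1$ and $z'=2t-1$ for $x=-1$. The resulting values are $t$ and $t^2-t$. Put $\tau=t-t^2/2\in[0,t]$. Then $e^{-t}\le1-\tau$. Also $e^{t-t^2}\le1+\tau$, because $\ln(1+\tau)\ge\tau-\tau^2/2\ge t-t^2$. The average of these two bounds is $1$.
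\end{proof}

\begin{lemma}\label{lem:gain}
In the rewound process, $\Pr[\mathcal E_j\text{ holds and }\bar G<(1-2\gamma^2)w]\le2\gamma^2$.
\end{lemma}
\begin{proof}
Condition on $S_0$ and $r_{<j}$. Let $\ell_{k,i}$ indicate that $i$ is live in round $k$, and define
\[
\Delta_{k,i}=\ell_{k,i}\,\partial_if_{Z_k}(y_k^{<i}),\qquad\bar\Delta_i=\frac1K\sum_k\Delta_{k,i},\qquad h_{k,i}(z)=z\Delta_{k,i}-\lambda\ell_{k,i}(z-b_i)^2.
\]
By~\eqref{eq:multi}, $f_{Z_k}(y_k)-f_{Z_k}(0)=\sum_iz_{k,i}\Delta_{k,i}$. By~\eqref{eq:cap} and $\lambda\Lambda=w$, we have $wc_k\ge w-\lambda\sum_i\ell_{k,i}(z_{k,i}-b_i)^2$. Together these give $G_k\ge w+\sum_ih_{k,i}(z_{k,i})$.

The update of $z_i$ is the one in Lemma~\ref{lem:regret}, with
\[
g_k=\mathbf 1[i_k=i]\,\ell_{k,i}\big(a_k\xi_{k,i}-2\lambda(z_{k,i}-b_i)\big)\in[-2,2].
\]
Given $r_j$, the earlier rounds and $Z_k$, the mean of $g_k$ is $h_{k,i}'(z_{k,i})/(d+1)$, again by~\eqref{eq:multi}. Let $R_i$ be the regret of this learner. Since $\ell_{k,i}\le1$,
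\begin{equation}\label{eq:gain}
\bar G\ge w+\sum_i\phi(\bar\Delta_i,r_{j,i})-\sum_iR_i.
\end{equation}
The choice of $K$ gives $\E\sum_iR_i\le\gamma^4w$. So $\sum_iR_i\le\gamma^2w$, except with probability $\gamma^2$.

It remains to bound the middle term. We can generate the records as follows. First draw the whole sequence $(\sigma_k,Z_k,S_k)_k$, the indices $i_k$, and independent uniform variables in $[0,1]$, one for each $\xi_{k,i}$ and one for each $a_k$. Call all of this $\omega$. It is independent of $r_j$. Then, round by round, use the uniform variables to sample $\xi_k\sim y_k^{<i_k}$ and a bit $a_k$ with mean $f_{Z_k}(\xi_k)$.

Fix $\omega$. We claim that $z_{k,i}$ depends only on the first $i$ bits of $r_j$. This holds for $k=1$. The value changes only in a round with $i_k=i$. In such a round, $\ell_{k,i}$, $\xi_k$ and $a_k$ are determined by the first $i-1$ coordinates of $z_k$ and $b$. The claim follows by induction on $k$. Consequently, $\bar\Delta_i$ depends only on the first $i-1$ bits of $r_j$.

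Suppose for a moment that $r_j$ is uniform. Applying Lemma~\ref{lem:bit} to the bits $d,d-1,\dots,1$ in turn gives
\[
\E\exp\Big(-\frac1{4\lambda}\sum_i\phi(\bar\Delta_i,r_{j,i})\Big)\le1.
\]
Thus at most $e^{-2J}2^d$ values of $r_j$ satisfy $\sum_i\phi(\bar\Delta_i,r_{j,i})<-8\lambda J=-\gamma^2w$. The actual distribution of $r_j$ given $\omega$ is $\pi$. Under $\pi$, those values for which $\mathcal E_j$ also holds have total probability at most $e^{-J}\le\gamma^2$. The lemma now follows from~\eqref{eq:gain}.
\end{proof}

\begin{lemma}\label{lem:level}
For every $j\in[H]$, we have $A_j-A_{j-1}+w\,\E\chi_j\ge w(\Pr[\mathcal E_j]-7\gamma^2)$.
\end{lemma}
\begin{proof}
If the final call at level $j$ exits early, then $Y_j^*=0$, and the queries that define $A_j$ and $A_{j-1}$ have the same distribution. Suppose instead that it returns in round $k$, and condition on the history before Step~3(c). The call in that step is the final call at level $j-1$. So the two queries are answered $1$ with probabilities $\theta_kf_{Z_k}(y_k)+(1-\theta_k)f_{Z_k}(0)$ and $f_{Z_k}(0)$, respectively. Moreover, $\chi_j=1$ with probability at least $\theta_kc_k$. Hence
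\[
A_j-A_{j-1}+w\,\E\chi_j\ge(1-\gamma^2)\,\E\Big[\frac1K\sum_k\theta_kG_k\Big],
\]
where the expectation on the right is over the real process.

The update of $\theta$ is the one in Lemma~\ref{lem:regret}, with $h_k(\theta)=\theta G_k$, $D=d+1$, and
\[
g_k=\mathbf 1[i_k=d+1](a_k+wc_k)-\mathbf 1[i_k=1]a_k.
\]
So the last expectation is at least $\E\max\{\bar G,0\}-\gamma^4w$. Let $P$ be the probability that $\bar G\ge(1-2\gamma^2)w$ in the real process. Lemmas~\ref{lem:tv} and~\ref{lem:gain} give $P\ge\Pr[\mathcal E_j]-3\gamma^2$. Therefore
\[
A_j-A_{j-1}+w\,\E\chi_j\ge(1-\gamma^2)(1-2\gamma^2)wP-\gamma^4w\ge w(P-4\gamma^2)\ge w(\Pr[\mathcal E_j]-7\gamma^2).\qedhere
\]
\end{proof}

\subsection{Proof of Our Main Theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V=\sum_j(1-\chi_j)$ be the number of rows of $Y^*$ that are not faithful. Sum Lemma~\ref{lem:level} over $j$, and use Lemma~\ref{lem:info} and $wH=1/\gamma$. This gives
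\[
A_H-w\,\E V\ge A_0-8\gamma.
\]
By Markov's inequality, $\Pr[V>\gamma H]\le w\,\E V$. So with probability at least $A_0-8\gamma$, the query $u^{\mathrm{near}}$ is answered $1$ and $V\le\gamma H$. All rows of $Y^*$ are admissible. By Lemma~\ref{lem:near}, the probability that $V\le\gamma H$ and $\langle v,u^{\mathrm{near}}\rangle<(1-\delta)\eta d$ is at most $2\gamma$. Thus the second probability in the theorem is at least $A_0-10\gamma\ge A_0-\delta$. The first probability equals $1-A_0$.

Let $q_j$ be the largest number of queries that $\Probe(j)$ can make. Then $q_0=0$ and $q_j+1\le(KN+1)(q_{j-1}+1)$. Hence
\[
q_H\le(KN+1)^H=d^{O(H)}=2^{O(\eta\sqrt{s\log d}+\log d)}.
\]
The exact number of queries is determined by the schedule. There are $d^{O(H)}$ calls, and each does $\poly(d)$ work of its own. At most $H$ nontrivial calls are open at once, each holding $\poly(d)$ numbers.
\end{proof}

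\section{Bounding the Total Variation Distance}\label{sec:tv}
We now prove Lemma~\ref{lem:tv}. Fix $j$, and condition on $S_0$ and $r_{<j}$. A decoy then acts on the state of the sketch as one step of a fixed Markov chain. Let $P_t(Z)$ be the distribution of the state after $t$ decoys, starting from $Z$.

For a state $S$ and a vector $\xi\in\cube$, consider the following experiment. Draw $\sigma\in[N]$ uniformly, and run $\sigma-1$ decoys from $S$ to reach a state $Z$. Then run $Y\gets\Probe(j-1)$ and query $u\sim Q(Y;\xi)$, reaching a state $Z'$. Define
\[
g_S(\xi)=\E\,\TVD\big(P_{N-\sigma}(Z'),\,P_{N-\sigma+1}(Z)\big).
\]
This measures the trace that a hidden query with vote $\xi$ leaves at the end of the round.

\begin{lemma}\label{lem:trace}
For every state $S$ and $q=1+\rho^{-2}$, we have $\|g_S\|_q\le(s/N)^{1/4}$.
\end{lemma}
\begin{proof}
If $\xi$ is uniform, then the step from $Z$ to $Z'$ is itself a decoy. Let $W_0=S,W_1,\dots,W_N$ be the states along $N$ decoys. By Pinsker's inequality, Jensen's inequality and the Markov property,
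\[
(\E_\xi g_S(\xi))^2\le\frac1N\sum_{\sigma=1}^NI(W_N;W_\sigma\mid W_{\sigma-1})=\frac1N\sum_{\sigma=1}^N\big(\mathsf H(W_N\mid W_{\sigma-1})-\mathsf H(W_N\mid W_\sigma)\big)\le\frac sN.
\]
Nothing in the experiment depends on $\xi$ until $u$ is drawn. Condition on everything before that point. The expected distance given $u$ is then a function of $u$ with values in $[0,1]$. Apply Lemma~\ref{lem:smooth} to it, and average over the conditioning. This shows that $g_S=T_\rho h$ for some $h:\cube\to[0,1]$. Since $\E h=\E g_S$, Theorem~\ref{thm:hyper} gives $\|g_S\|_q\le\|h\|_2\le(\E h)^{1/2}\le(s/N)^{1/4}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tv}]
Suppose that the records of the two processes agree before round $k$. Use the same $\sigma_k,Z_k,i_k,\xi_k$ and $a_k$ in both, and let $Z'$ be the state after the query in Step~3(e). Then $S_k$ has distribution $P_{N-\sigma_k}(Z')$ in the real process and $P_{N-\sigma_k+1}(Z_k)$ in the rewound process. Couple these two distributions optimally. Given $r_j$, the earlier records and $\xi_k$, the records of round $k$ differ with probability $g_{S_{k-1}}(\xi_k)$. So the probability in the lemma is at most
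\begin{equation}\label{eq:hybrid}
\sum_{k=1}^K\E\big[\mathbf 1[\mathcal E_j]\,g_{S_{k-1}}(\xi_k)\big],
\end{equation}
where the expectation is over the \emph{rewound} process.

Fix $k$, condition on $S_{k-1}$, and write $g=g_{S_{k-1}}$. In the rewound process, $r_j$ still has distribution $\pi$ under this conditioning. Given also $r_j$, the earlier records and $i_k$, we have $\xi_k\sim z_k^{\le t}$ for some $t$ such that the first $t$ coordinates are live. Compare this distribution with $\xi\sim b^{\le t}$. By~\eqref{eq:cap}, the likelihood ratio has second moment
\[
\prod_{i\le t}\Big(1+\frac{(z_{k,i}-b_i)^2}{1-(1-\gamma)^2}\Big)\le e^{(\Lambda+4)/\gamma}
\]
under $\xi\sim b^{\le t}$. Since $q\ge2$, Jensen's inequality and Cauchy--Schwarz give
\[
\big(\E_{\xi\sim z_k^{\le t}}\,g(\xi)\big)^q\le\big(\E_{\xi\sim z_k^{\le t}}\,g(\xi)^{q/2}\big)^2\le e^{(\Lambda+4)/\gamma}\sum_{t'=0}^d\E_{\xi\sim b^{\le t'}}\,g(\xi)^q=:\Phi(r_j).
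\]
The bound $\Phi(r_j)$ no longer depends on the state of the learners. If $r_j$ were uniform, then $\xi\sim b^{\le t'}$ would be uniform for every $t'$. So the uniform average of $\Phi$ is $(d+1)e^{(\Lambda+4)/\gamma}\|g\|_q^q$. On $\mathcal E_j$ we have $\pi(r_j)\le e^J2^{-d}$. Using Jensen's inequality, $1/q\le\rho^2\le1$, and Lemma~\ref{lem:trace}, we get
\[
\E\big[\mathbf 1[\mathcal E_j]\,g(\xi_k)\big]\le\big(\E\big[\mathbf 1[\mathcal E_j]\,\Phi(r_j)\big]\big)^{1/q}\le\big((d+1)e^{J+(\Lambda+4)/\gamma}\big)^{1/q}\|g\|_q\le X\Big(\frac sN\Big)^{1/4}\le\frac{\gamma^2}K.
\]
Hence~\eqref{eq:hybrid} is at most $\gamma^2$.
\end{proof}

\section{Attack Against Turnstile Streaming Algorithms}\label{sec:streams}
An $s$-bit streaming algorithm is one that keeps at most $s$ bits between updates. It may use fresh coins and a free read-only random string.

\begin{theorem}\label{thm:gap}
For all constants $0<\alpha<\beta<1$ and $\delta>0$ there is a constant $C$ such that the following holds for all $s\ge2$ and $n\ge Cs$. There is an adversary that makes at most $n\cdot2^{C\sqrt{s\log s}}$ updates, each of magnitude at most $C$, against which every $s$-bit algorithm for the $\ell_0$ gap norm problem errs on its last output with probability at least $1/2-\delta$.

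Consequently, for $m\ge n^2$, an algorithm that is robust at each time needs $\Omega(\min\{n,\log^2m/\log\log m\})$ bits to solve the $\ell_0$ gap norm problem, or to approximate $F_p$ within a constant factor for any $p\ge0$.
\end{theorem}
\begin{proof}
Let $\kappa$ be the least positive integer with $1-2^{-\kappa}>\beta$, and let $\delta'=\min\{\delta,\alpha/\kappa,1/4\}$. We apply Theorem~\ref{thm:main} with error $\delta'$, correlation $\eta=1-\delta'$, and dimension $d=\kappa d'$, where $d'$ is a large constant multiple of $s$. Note that $\eta^{-2}\le2\le s$.

Encode $u\in\cube$ as a vector $E(u)\in\mathbb Z^n$ as follows. Cut $u$ into $d'$ blocks of $\kappa$ signs, and read each block as a number in $\{0,\dots,2^\kappa-1\}$. Repeat each number $\lfloor n/d'\rfloor$ times and pad with zeros. A streaming algorithm now gives an $s$-bit stateful sketch. To initialize it, add $E(v)$. To query $u$, subtract $E(u)$, take the current output as the answer, and add $E(u)$ back. Each addition or subtraction is sent as exactly $n$ updates, some of which may be zero.

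Run the attack, choose $u$ to be $u^{\mathrm{near}}$ or $u^{\mathrm{far}}$ by a fair coin, and end the stream at $\bx=E(v)-E(u)$. If $\langle v,u\rangle\ge(1-\delta')^2d$, then $u$ and $v$ differ in at most $\delta'd$ positions, so $\|\bx\|_0\le\delta'\kappa n\le\alpha n$. If $u=u^{\mathrm{far}}$, then each block differs independently with probability $1-2^{-\kappa}>\beta$. For large enough $d'$ and $n/d'$, Hoeffding's inequality gives $\|\bx\|_0\ge\beta n$, except with probability $\delta$. The last output is therefore wrong with probability at least $(1-\delta'-\delta)/2\ge1/2-\delta$. Since $d=O(s)$, the stream has length $n\cdot2^{O(\sqrt{s\log s})}$.

For the space bound, take $\delta=1/10$ and $s=\lfloor c\min\{n,\log^2m/\log\log m\}\rfloor$ for a small constant $c>0$. Then $n\ge Cs$, and the stream has length at most $n\sqrt m\le m$. For a given algorithm, fix a schedule under which the error probability is at least $2/5$. The error then occurs at a fixed time, so the algorithm is not robust at each time.

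Finally, take $\beta=1/3$. Then $\kappa=1$, so $\bx\in\{-1,0,1\}^n$ and $F_p(\bx)=\|\bx\|_0$ for every $p$. A constant-factor approximation of $F_p$ thus solves the gap problem on these streams when $\alpha$ is a small enough constant.
\end{proof}

\begin{theorem}\label{thm:eps}
For every constant $p\ge0$ there is a constant $c>0$ such that the following holds for large $n$, $m\ge n^2$ and $n^{-c}\le\eps\le c$. A $(1\pm\eps)$-approximation algorithm for $F_p$ that is robust at each time needs
\[
\Omega\left(\min\left\{n,\ \frac{\log^2m}{\eps^2\log(\eps^{-1}\log m)}\right\}\right)
\]
bits, even if all updates are $\pm1$. If $p\ne1$, this holds even if all frequencies stay in $\{0,1,2\}$.
\end{theorem}
\begin{proof}
Let $E(u)\in\{0,1\}^{2d}$ be the indicator vector of the set $\{(i,u_i):i\in[d]\}$. For $p\ne1$, query $u$ at the vector $E(v)+E(u)$. For $p=1$, query it at $E(v)-E(u)$. If $u$ and $v$ differ in $h$ positions, then $F_p$ equals $2^p(d-h)+2h$ in the first case and $2h$ in the second. In both cases,
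\[
F_p=\mu d+\nu\langle v,u\rangle
\]
for constants $\mu>0$ and $\nu\ne0$ that depend only on $p$. Set $\eta=3\eps(\mu+|\nu|)/|\nu|$, which is at most $9/10$ if $c$ is small. A correct estimate of $F_p$ determines $\langle v,u\rangle$ up to an additive error of $\eta d/3$. Answer $0$ if the resulting estimate of $\langle v,u\rangle$ is at least $\eta d/2$, and answer $1$ otherwise. This turns the algorithm into a stateful sketch.

Let $s$ be the integer part of $c_1$ times the minimum in the statement, for a small constant $c_1>0$, and suppose that the algorithm uses at most $s$ bits. For large $n$ we have $s\ge\eta^{-2}$, since $\eps\ge n^{-c}$ and $m\ge n^2$. Apply Theorem~\ref{thm:main} with $\delta=1/10$ and $d=\lceil\max\{C,500\}\,s\rceil$. Then $2d\le n$ if $c_1$ is small. By Hoeffding's inequality, $\langle v,u^{\mathrm{far}}\rangle\le\eta d/10$, except with probability $e^{-\eta^2d/200}\le1/10$. Choosing the last query by a fair coin, as before, makes the last estimate wrong with probability at least $2/5$.

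Since $\log d=O(\log(\eps^{-1}\log m))$, the logarithm of the number of queries is
\[
O\big(\sqrt{c_1}\log m+\log\log m+c\log n\big).
\]
This is at most $\frac14\log m$ for small $c_1$ and $c$ and large $n$. Each query takes $2d\le n$ updates, so the stream has length at most $m$. Fixing the schedule gives an error at a fixed time, which contradicts robustness.
\end{proof}

For completeness, we prove the standard oblivious upper bound used in the first row of Table~\ref{tab}.

\begin{lemma}\label{lem:oblivious}
On an oblivious stream of length $m\ge n$, the $\ell_0$ gap norm problem can be solved at all times, with probability at least $1-1/m$, using $O(\log m\log\log m)$ bits including all randomness.
\end{lemma}
\begin{proof}
Choose coordinates $i_1,\dots,i_k$, where $k=O(\log m)$, by a random walk on a constant-degree expander on $[n]$. The walk is described by $\log n+O(k)$ bits. Independently choose primes $p_1,\dots,p_k$, each uniform among the first $C'\log m$ primes, for a large constant $C'$. Maintain the residues $x_{i_l}\bmod p_l$. Each prime and each residue takes $O(\log\log m)$ bits. Output $1$ if more than an $(\alpha+\beta)/2$ fraction of the residues are nonzero, and output $0$ otherwise.

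Fix a time and put $\tau=(\beta-\alpha)/5$. By the expander Chernoff bound~\cite{Gil98}, a $k$-step stationary walk on such an expander estimates the density of any fixed set within $\tau$, except with probability $O(e^{-\Omega(\tau^2k)})$. Apply this to the support of $\bx$. A nonzero entry has magnitude $\poly(m)$, and hence has $O(\log m)$ prime factors. So for large $C'$, it vanishes modulo $p_l$ with probability at most $\tau/2$. By Hoeffding's inequality, this happens for at most $\tau k$ indices $l$, except with probability $e^{-\Omega(\tau^2k)}$. Outside these two events, the fraction of nonzero residues is within $2\tau$ of $\|\bx\|_0/n$, and the output is correct. A union bound over the $m$ times finishes the proof.
\end{proof}

\begin{thebibliography}{GLLMWYZ26}
\small
\bibitem[AMS99]{AMS99} N. Alon, Y. Matias, and M. Szegedy. The space complexity of approximating the frequency moments. \emph{J. Comput. Syst. Sci.}, 1999.
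\bibitem[BJWY22]{BJWY22} O. Ben-Eliezer, R. Jayaram, D. P. Woodruff, and E. Yogev. A framework for adversarially robust streaming algorithms. \emph{J. ACM}, 2022.
\bibitem[CGS22]{CGS22} A. Chakrabarti, P. Ghosh, and M. Stoeckl. Adversarially robust coloring for graph streams. \emph{ITCS}, 2022.
\bibitem[CNSSS24]{CNSSS24} E. Cohen, J. Nelson, T. Sarl\'os, M. Singhal, and U. Stemmer. One attack to rule them all: Tight quadratic bounds for adaptive queries on cardinality sketches. arXiv:2411.06370.
\bibitem[CS24]{CS24} A. Chakrabarti and M. Stoeckl. Finding missing items requires strong forms of randomness. \emph{CCC}, 2024.
\bibitem[CS26]{CS26} E. Cohen and U. Stemmer. No escape from the quadratic barrier: Adaptive attacks on linear $\ell_2$ sketches. arXiv:2610.25008.
\bibitem[EMM20]{EMM20} O. Etesami, S. Mahloujifar, and M. Mahmoody. Computational concentration of measure: Optimal bounds, reductions, and more. \emph{SODA}, 2020.
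\bibitem[Gil98]{Gil98} D. Gillman. A Chernoff bound for random walks on expander graphs. \emph{SIAM J. Comput.}, 1998.
\bibitem[GKKRW08]{GKKRW08} D. Gavinsky, J. Kempe, I. Kerenidis, R. Raz, and R. de Wolf. Exponential separation for one-way quantum communication complexity, with applications to cryptography. \emph{SIAM J. Comput.}, 2008.
\bibitem[GLLMWYZ26]{GLLMWYZ26} E. Gribelyuk, H. Lin, X. Lyu, M. Majid, D. P. Woodruff, H. Yu, and S. Zhou. Adaptive data analysis and adversarial robustness on insertion-deletion streams. arXiv:2611.08699.
\bibitem[GLWYZ24]{GLWYZ24} E. Gribelyuk, H. Lin, D. P. Woodruff, H. Yu, and S. Zhou. A strong separation for adversarially robust $\ell_0$ estimation for linear sketches. \emph{FOCS}, 2024.
\bibitem[GLWYZ25]{GLWYZ25} E. Gribelyuk, H. Lin, D. P. Woodruff, H. Yu, and S. Zhou. Lifting linear sketches: Optimal bounds and adversarial robustness. arXiv:2503.19629.
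\bibitem[GLWYZ26a]{GLWYZ26a} E. Gribelyuk, H. Lin, D. P. Woodruff, H. Yu, and S. Zhou. Adversarial robustness on insertion-deletion streams. \emph{STOC}, 2026. arXiv:2602.20854.
\bibitem[GLWYZ26b]{GLWYZ26b} E. Gribelyuk, H. Lin, D. P. Woodruff, H. Yu, and S. Zhou. Adversarial robustness for small frequency moments and a weak equivalence theorem for turnstile streams. arXiv:2607.06312.
\bibitem[HW13]{HW13} M. Hardt and D. P. Woodruff. How robust are linear sketches to adaptive inputs? \emph{STOC}, 2013.
\bibitem[KMNS21]{KMNS21} H. Kaplan, Y. Mansour, K. Nissim, and U. Stemmer. Separating adaptive streaming from oblivious streaming using the bounded storage model. \emph{CRYPTO}, 2021.
\bibitem[KNW10]{KNW10} D. M. Kane, J. Nelson, and D. P. Woodruff. An optimal algorithm for the distinct elements problem. \emph{PODS}, 2010.
\bibitem[LZ23]{LZ23} S. Lovett and J. Zhang. Streaming lower bounds and asymmetric set-disjointness. \emph{FOCS}, 2023.
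\bibitem[O'D14]{OD14} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem[SU15]{SU15} T. Steinke and J. Ullman. Interactive fingerprinting codes and the hardness of preventing false discovery. \emph{COLT}, 2015.
\bibitem[Tar08]{Tar08} G. Tardos. Optimal probabilistic fingerprint codes. \emph{J. ACM}, 2008.
\bibitem[WZ21]{WZ21} D. P. Woodruff and S. Zhou. Tight bounds for adversarially robust streams and sliding windows via difference estimators. \emph{FOCS}, 2021.
\bibitem[Yao82]{Yao82} A. C. Yao. Theory and applications of trapdoor functions. \emph{FOCS}, 1982.
\bibitem[Zin03]{Zin03} M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. \emph{ICML}, 2003.
\end{thebibliography}

\end{document}
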